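\documentclass[11pt,a4paper,abstract=true,headings=small]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\begin{document}
\title{Continuity of the density of states for planar elliptic operators with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the density of states of every uniformly elliptic divergence type operator in the plane with real, bounded, measurable coefficients is log-H\"older continuous at all energies. No regularity, periodicity or randomness is assumed, and the exponent depends only on the ellipticity constant. In particular, every ergodic medium of this kind has a continuous integrated density of states. In dimension three and higher the corresponding statement is known to be false.
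\end{abstract}

\section{Introduction and main result}

Let $H=-\rho^{-1}\dv A\nabla+V$ be a self-adjoint elliptic operator on $\R^d$ with bounded coefficients, and $\chi_I(H)$ its spectral projection for an interval $I$. The density of states of $H$ is called log-H\"older continuous if
\begin{equation}\label{eq:DOS}
\frac{1}{|Q|}\tr\bigl(\one_Q\,\chi_I(H)\,\one_Q\bigr)\leq\frac{C}{(\log(1/|I|))^{\kappa}}
\end{equation}
for all short intervals $I$ in a bounded energy range and all sufficiently large cubes $Q$. For ergodic coefficients the left-hand side converges to the density of states measure of $I$. Thus \eqref{eq:DOS} implies that the integrated density of states has no jumps. The problem is to decide for which classes of operators this follows from bounds on the coefficients alone.

For ergodic Schr\"odinger operators on $\R$ and on $\Z^d$, log-H\"older continuity with $\kappa=1$ is due to Craig and Simon \cite{CS1,CS2}, see also \cite{DS}. Continuity in the multi-dimensional continuum is Problem~14 in Simon's list \cite{Simon}. Bourgain and Klein \cite{BK} solved it for $-\Delta+V$ with bounded $V$ in dimensions two and three, with $\kappa=1/4$ and $\kappa=1/8$. Singular potentials were treated in \cite{KT}. These proofs use a Carleman estimate for the Laplacian at large scales.

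Much less is known if the medium enters through the leading coefficient $A$, as it does for acoustic and electromagnetic waves. There $A$ is typically discontinuous. Wegner estimates yield continuity for alloy type models with independent and regularly distributed coupling constants \cite{FK,DV}. The uncertainty relations of \cite{SS} need no regularity of $A$, but are restricted to low energies. Neither tool applies to a general ergodic medium, for example a quasi-periodic two-phase composite. For $d\geq3$ there is no general result: Filonov \cite{Filonov} constructed periodic H\"older continuous coefficients with a compactly supported eigenfunction, and for them the integrated density of states jumps. To our knowledge, the case $d=2$ has remained open. We settle it here.

Let $K\geq1$, and let $A\colon\R^2\to\R^{2\times2}$ and $\rho,V\colon\R^2\to\R$ be measurable. We assume that $V$ is bounded, $A$ is symmetric, and
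\begin{equation}\label{eq:ell}
K^{-1}\leq A\leq K,\qquad K^{-1}\leq\rho\leq K .
\end{equation}
For an open set $G\subset\R^2$ let $H_G$ be the self-adjoint operator in $L^2(G,\rho\dd x)$ given by the closed form
\[
H^1_0(G)\ni u\mapsto\int_G\bigl(A\nabla u\cdot\nabla\bar u+V|u|^2\rho\bigr)\dd x,
\]
and put $H=H_{\R^2}$. Our result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_*>0$ with the following property. For all $K\geq1$ and $E_0>0$ there is $C=C(K,E_0)$ such that
\[
\frac1{|Q|}\tr\bigl(\one_Q\,\chi_I(H)\,\one_Q\bigr)\leq\frac{C}{(\log(1/\varepsilon))^{c_*/K}}
\]
whenever $A$ and $\rho$ satisfy \eqref{eq:ell}, $|V|\leq E_0$, $\varepsilon\in(0,1/2]$, $I\subset[-E_0,E_0]$ is an interval of length at most $\varepsilon$, and $Q$ is a square of side at least $\log(1/\varepsilon)$.
\end{theorem}

A local version, which also bounds the number of Dirichlet eigenvalues in $I$ on an arbitrary bounded open set, is Theorem~\ref{thm:local} in Section~\ref{sec:dos}.

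\begin{remark}
\begin{enumerate}[(i)]
\item Let $(A,\rho,V)$ be a $\Z^2$- or $\R^2$-stationary random field obeying the above bounds. Its density of states measure is $\mathcal N(I)=\mathbb E\tr(\one_{[0,1]^2}\chi_I(H)\one_{[0,1]^2})$. Taking expectations in Theorem~\ref{thm:main} gives $\mathcal N(I)\leq C(\log(1/|I|))^{-c_*/K}$. Hence $\mathcal N$ has no atoms, and a fixed energy is almost surely not an eigenvalue. This covers random checkerboards, Poisson inclusions, displacement models and quasi-periodic composites of arbitrary contrast. The choices $A=\epsilon^{-1}$, $\rho=1$ and $A=1$, $\rho=\epsilon$ give the two polarizations of light in a planar medium with permittivity $\epsilon$.
\item The logarithmic form of the bound cannot be improved. A periodic array of potential wells at distance $\ell$ has a band of width $O(\e^{-c\ell})$ which carries $\ell^{-2}$ states per unit area. We do not determine the optimal exponent.
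\item Our proof uses that the coefficients are real. With a magnetic field, jumps do occur, as the Landau Hamiltonian shows.
\end{enumerate}
\end{remark}

The overall plan is that of \cite{BK}. After imposing $O(N)$ linear conditions, a function in the range of $\chi_I(H)$ has size $\e^{-N}$ on a unit disc. If unique continuation carries this smallness over a distance $R$ at a cost $\exp(R^\beta)$, then a disc of radius $R$ holds only $O(R^\beta)$ states. Everything depends on reaching some $\beta<2$.

For $A=1$, a bound with any $\beta>1$ follows from the work of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}. For related results with potentials of one sign or without potential, see \cite{KSW,DKW,Zhu}. We use the main idea of \cite{LMNN}. One removes small discs from the nodal domains until the complement of what remains is relatively dense. This lifts the bottom of the Dirichlet spectrum, so that the potential can be divided out. A quasiconformal map then turns the solution into a function which is harmonic outside the images of the discs.

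For measurable $A$ this map is far from conformal, and the radii of the image holes differ by powers of $R$. A standard Carleman weight which is steep enough for the smallest holes is far too expensive. Adding a charge in each small hole is cheap, but may flatten the weight near other holes. We therefore choose the charges by Brouwer's theorem. A sublevel set estimate for gradients of subharmonic functions shows that only $O(R^{2-c/K})$ of them are non-zero.

The argument with nodal domains needs exact solutions. To pass to spectral subspaces we use the relation between uncertainty principles and the movement of eigenvalues, cf.~\cite{BLS}, together with Wegner's averaging over a coupling constant \cite{Wegner}.

In Section~\ref{sec:weight} we construct the weight, and in Section~\ref{sec:three} we prove the unique continuation estimate. Section~\ref{sec:approx} contains two approximation lemmas. The main theorem is proved in Section~\ref{sec:dos}. Throughout, $B_r(x)$ is the open disc with radius $r$ and center $x$, $B_r=B_r(0)$, and $\R^2$ is identified with $\mathbb C$.

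\section{Sublevel set estimates and a weight adapted to many holes}\label{sec:weight}

For a square $Q$ we write $\ell(Q)$ for its side and $\lambda Q$ for the concentric square of side $\lambda\ell(Q)$. Sublevel sets of functions with $\Delta\psi\geq1$ have been studied in \cite{Steinerberger,Green}. We need a power bound for the sublevel sets of the gradient.

\begin{lemma}\label{lem:sub}
There are absolute constants $\gamma\in(0,1/256]$ and $C$ such that the following holds. Let $Q_0$ be a unit square, and let $\psi$ be real and $C^1$ near $\overline{2Q_0}$, with $\Delta\psi\geq1$ in the sense of distributions. Then for all $t>0$
\[
|\{y\in Q_0\colon|\nabla\psi(y)|\leq t\}|\leq C\Bigl(t\int_{2Q_0}|\nabla\psi|\Bigr)^{\gamma}.
\]
\end{lemma}

\begin{proof}
We fix $\gamma\leq1/256$ at the end, and all constants before that are independent of $\gamma$. Let $E$ be the set in question, assume $|E|>0$, and put $\nu=\Delta\psi$. For a dyadic subsquare $Q$ of $Q_0$ define
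\[
d(Q)=\frac{|E\cap Q|}{|Q|},\qquad S(Q)=\int_{2Q}|\nabla\psi|,\qquad\Theta(Q)=d(Q)\Bigl(\frac{\ell(Q)^4}{S(Q)}\Bigr)^\gamma .
\]
Testing $\nu$ with a cutoff function gives
\begin{equation}\label{eq:mass}
\ell(Q)^2\leq\nu(\tfrac32Q)\leq CS(Q)/\ell(Q).
\end{equation}
Hence $\Theta(Q)\leq(C\ell(Q))^\gamma$, and $\Theta$ attains its maximum at some square $Q$, of side $\ell$. From $\Theta(Q_0)\leq\Theta(Q)$ we get $|E|\leq(C\ell S(Q_0))^\gamma$. It suffices to prove $\ell\leq Ct$.

Let $Q'\subset Q$ be dyadic of side $2^{-k}\ell$. Maximality and $2Q'\subset2Q$ give
\begin{equation}\label{eq:up}
d(Q')\leq2^{4k\gamma}\Bigl(\frac{S(Q')}{S(Q)}\Bigr)^\gamma d(Q)\leq2^{4k\gamma}d(Q).
\end{equation}
Since $d(Q)$ is the mean of the $4^k$ numbers $d(Q')$, it follows that
\begin{equation}\label{eq:low}
d(Q')\geq\bigl(1-4^k(2^{4k\gamma}-1)\bigr)d(Q).
\end{equation}
Take $k=2$ and a square $Q'$ touching the center of $Q$, so that $2Q'\subset Q$. The factor in \eqref{eq:low} is at least $1-128\gamma\geq\e^{-256\gamma}$. The first inequality in \eqref{eq:up} therefore yields
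\begin{equation}\label{eq:doubling}
\int_Q|\nabla\psi|\geq S(Q')\geq c_0S(Q),\qquad c_0=2^{-8}\e^{-256}.
\end{equation}

Rescale $Q$ to a unit square and multiply $\psi$ by a constant so that $S(Q)=1$. By \eqref{eq:mass} we then have $\nu(\frac32Q)\leq C$, and $|\nabla\psi|\leq t'$ on $E$ with some $t'\leq Ct/\ell$. Let $\mu$ be the normalized Lebesgue measure on $E\cap Q$. By \eqref{eq:up}, $\mu(B_r(z))\leq Cr^{3/2}$ for all $z$ and $r$. Thus the function
\[
g(y)=1+\int_{\frac32Q}|y-z|^{-5/4}\dd\nu(z)
\quad\text{satisfies}\quad\int g\dd\mu+\int_Qg\dd y\leq C .
\]
Put $F=4\partial\psi$, so that $|F|=2|\nabla\psi|$ and $\bar\partial F=\nu$. The difference
\[
F(y)-\frac1\pi\int_{\frac32Q}\frac{\dd\nu(z)}{y-z}
\]
is holomorphic in the interior of $\frac32Q$ and has bounded $L^1$-norm there. Hence its derivative is bounded on $Q$. Moreover,
\[
\Bigl|\frac1{y-z}-\frac1{y'-z}\Bigr|\leq C|y-y'|^{1/4}\bigl(|y-z|^{-5/4}+|y'-z|^{-5/4}\bigr).
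\]
Consequently, for almost all $y,y'$ in the same dyadic square $Q'\subset Q$ of side $2^{-k}$,
\[
|F(y)|\leq|F(y')|+C2^{-k/4}\bigl(g(y)+g(y')\bigr).
\]
Suppose that $\mu(Q')\geq|Q'|/2$ for all these squares. We average over $y'\in Q'$ with respect to $\mu$, integrate over $y\in Q'$, and sum over $Q'$. With \eqref{eq:doubling} this gives
\[
2c_0\leq\int_Q|F|\leq2t'+C2^{-k/4}.
\]
Now fix $k$ with $C2^{-k/4}\leq c_0$. Then fix $\gamma$ so small that the factor in \eqref{eq:low} is at least $1/2$ for this $k$. We obtain $t'\geq c_0/2$, that is, $\ell\leq Ct$.
\end{proof}

We measure the growth of a function $\psi$ near a disc by
\[
\Gamma_\psi(y,\ell)=\max_{\overline{B_{6\ell}(y)}}\psi-\max_{\overline{B_{3\ell}(y)}}\psi .
\]

\begin{lemma}\label{lem:growth}
There is an absolute constant $C_1$ such that every subharmonic $C^1$-function $\psi$ near $\overline{B_{6\ell}(y)}$ satisfies
\[
(\Delta\psi)(B_\ell(y))\leq C_1\Gamma_\psi(y,\ell),\qquad\frac1\ell\int_{B_\ell(y)}|\nabla\psi|\leq C_1\Gamma_\psi(y,\ell).
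\]
\end{lemma}

\begin{proof}
Let $y=0$, $\ell=1$, $\nu=\Delta\psi$, and let $\mathcal G$ be the Green function of $B_6$. By the Riesz decomposition,
\[
\max_{\overline{B_6}}\psi-\psi=\int_{B_6}\mathcal G(\cdot,z)\dd\nu(z)+h
\]
with $h\geq0$ harmonic. The left-hand side equals $\Gamma=\Gamma_\psi(0,1)$ at some $z_0\in\overline{B_3}$. Since $\mathcal G(z_0,z)\geq c(6-|z|)$, we get $\int_{B_6}(6-|z|)\dd\nu\leq C\Gamma$, which implies the first claim. Harnack's inequality gives $|\nabla h|\leq C\Gamma$ on $B_1$. Together with $\int_{B_1}|\nabla_x\mathcal G(x,z)|\dd x\leq C(6-|z|)$ this implies the second claim.
\end{proof}

We perturb the function
\[
\psi_0(y)=-\log|y|+\frac{|y|^2}{1000},\qquad\Delta\psi_0=\frac1{250}\ \text{ on }\R^2\setminus\{0\}.
\]

\begin{proposition}\label{prop:weight}
Let $a\in(0,1]$ and $b,C_0\geq1$, and let $R$ be sufficiently large depending on these numbers. Let $y_1,\dots,y_n\in\overline{B_5}$ and $\ell_1,\dots,\ell_n\geq R^{-b}$. Assume that the discs $B_{10\ell_j}(y_j)$ are pairwise disjoint and do not contain $0$, and that
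\begin{equation}\label{eq:count}
\#J\leq C_0R^2\Bigl(\sum_{j\in J}\ell_j^2\Bigr)^a\quad\text{for all }J\subset\{1,\dots,n\}.
\end{equation}
Put $\sigma=R^{2-a\gamma/4}$ and $L=(2b+1)\log R$. Then there is a subharmonic $U\in C^1(\R^2)$ with $|U|\leq\sigma/10$ on $B_{11}$ such that $\psi=\sigma\psi_0+U$ satisfies
\[
\Gamma_\psi(y_j,\ell_j)\geq L,\qquad j=1,\dots,n.
\]
\end{proposition}

\begin{proof}
We have $\ell_j\leq|y_j|/10$ and $\sum_j\ell_j^2\leq1$, hence $n\leq C_0R^2$. Let $\nu_j$ be the uniform measure of mass $C_1L$ on $B_{\ell_j}(y_j)$, and let $U_j=(2\pi)^{-1}\log|\cdot|*\nu_j$. Then $U_j\in C^1$, $\Delta U_j=\nu_j$, and $|U_j|\leq C(\log R)^2$ on $B_{11}$. For $q\in[0,1]^n$ set
\[
\psi^q=\sigma\psi_0+\sum_jq_jU_j .
\]
Let $\zeta\colon[0,\infty)\to[0,1]$ be continuous with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. The map
\[
q\mapsto\bigl(\zeta(\Gamma_{\psi^q}(y_j,\ell_j)/L)\bigr)_{j=1}^n
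\]
is continuous from $[0,1]^n$ to itself, so it has a fixed point $q$. Put $\psi=\psi^q$ and $U=\sum q_jU_j$. If $\Gamma_\psi(y_j,\ell_j)<L$, then $q_j=1$, which contradicts the first inequality of Lemma~\ref{lem:growth}. It remains to bound $U$.

Let $J=\{j\colon q_j>0\}$, $\delta=\gamma/4$ and $s=R^{-\delta}$. We claim that
\begin{equation}\label{eq:area}
\sum_{j\in J}\ell_j^2\leq CR^{-2\delta}.
\end{equation}
The indices with $\ell_j\leq R^{-1-\delta}$ contribute at most $C_0R^{-2\delta}$. Those with $|y_j|\leq10s$ contribute at most $Cs^2$, by disjointness. For each remaining $j\in J$ the disc $B_{\ell_j}(y_j)$ lies in the annulus $\{9s\leq|y|\leq6\}$, and $\Gamma_\psi(y_j,\ell_j)\leq2L$. By Lemma~\ref{lem:growth} and Chebyshev's inequality,
\[
|\nabla\psi|\leq T:=2C_1LR^{1+\delta}
\]
on at least half of this disc.

Cover the annulus by those squares $Q$ of a grid of mesh $s$ which meet it. Each $2Q$ has distance at least $6s$ from the origin, and $\int_{2Q}|\nabla\psi|\leq Cs(\sigma+nL)$. We apply Lemma~\ref{lem:sub} to $250\,\psi(s\,\cdot)/(\sigma s^2)$ on $s^{-1}Q$. Since $\sigma\geq R^{15/8}$, we find
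\[
\frac{|Q\cap\{|\nabla\psi|\leq T\}|}{|Q|}\leq C\Bigl(\frac{T}{\sigma s}\cdot\frac{\sigma+nL}{\sigma s^2}\Bigr)^\gamma\leq C\bigl(L^2R^{-3/4+4\delta}\bigr)^\gamma\leq CR^{-\gamma/2}.
\]
Summing over $Q$ proves \eqref{eq:area}. Now \eqref{eq:count} gives $\#J\leq CR^{2-2a\delta}$. Thus $|U|\leq CR^{2-2a\delta}(\log R)^2\leq\sigma/10$ on $B_{11}$ for large $R$.
\end{proof}

\section{A unique continuation estimate at large scales}\label{sec:three}

In this section and the next, $A$ satisfies \eqref{eq:ell}, $W$ is real and measurable with $|W|\leq M$, and
\[
P=-\dv A\nabla+W .
\]
Solutions are real weak solutions. We use their continuity, Harnack's inequality, and local boundedness, see \cite[Chapter~8]{GT}. The last of these says that if $Pu=f$ in $B_r(x)$ with $r\leq3$, then
\begin{equation}\label{eq:moser}
|u(x)|\leq C(K,M)\bigl(r^{-1}\|u\|_{L^2(B_r(x))}+r\|f\|_{L^2(B_r(x))}\bigr).
\end{equation}
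The same bound holds if $u\in H^1_0(G)$ solves $Pu=f$ in an arbitrary open set $G\ni x$, and $u$ and $f$ are extended by zero.

\begin{theorem}\label{thm:three}
Let $\beta=2-\gamma/(32K)$. There are $\Lambda=\Lambda(K)\geq4$ and $R_0=R_0(K,M)$ such that for $R\geq R_0$ every solution of $Pu=0$ in $B_{\Lambda R}$ satisfies
\[
\sup_{B_R}|u|\leq\e^{R^\beta}\sup_{B_1}|u|+\e^{-R}\sup_{B_{\Lambda R}}|u| .
\]
\end{theorem}

We recall two facts about $K'$-quasiconformal homeomorphisms $\Phi$ of the plane. The first is quasisymmetry \cite[Chapter~3]{AIM}:
\begin{equation}\label{eq:qs}
\frac{|\Phi(x)-\Phi(z)|}{|\Phi(x')-\Phi(z)|}\leq C(K')\max\{t^{K'},t^{1/K'}\},\qquad t=\frac{|x-z|}{|x'-z|}.
\end{equation}
The second is Astala's area distortion theorem \cite{Astala}, \cite[Chapter~13]{AIM}: for every disc $B$ and every measurable $E\subset B$,
\begin{equation}\label{eq:astala}
\frac{|\Phi(E)|}{|\Phi(B)|}\leq C(K')\Bigl(\frac{|E|}{|B|}\Bigr)^{1/K'}.
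\end{equation}
Both hold for $\Phi^{-1}$ as well. We put $K'=4K$. We fix $D\geq2$ and $\Lambda\geq4$ such that the right-hand side of \eqref{eq:qs} is at most $1/10$ for $t\leq1/D$, and at most $1/36$ for $t\leq2/\Lambda$.

Until the last step of the proof of Theorem~\ref{thm:three} we assume $|W|\leq\omega$, with a small $\omega=\omega(K)\leq1$, and all constants depend only on $K$. Let $R\geq10D$ and let $u$ be a bounded solution of $Pu=0$ in $B_{\Lambda R}$. Put $R'=\Lambda R/2$, $Z=\{u=0\}$ and $x_0=0$. Choose a maximal $2D$-separated subset $\{x_j\}_{j\geq1}$ of
\[
\{x\in B_{R'}\colon\dist(x,Z\cup\{0\})\geq2D\},
\]
and define
\[
G=B_{R'}\setminus\bigcup_{j\geq0}\overline{B_1(x_j)},\qquad\Omega=G\setminus Z .
\]
The following lemma is the first step of \cite{LMNN}. We include the proof since our coefficients are only measurable.

\begin{lemma}\label{lem:mult}
If $\omega$ is small enough, there is $p\in H^1(B_{R'})$ with $1/2\leq p\leq3/2$ such that $f=u/p$ satisfies $\dv(p^2A\nabla f)=0$ in $G$.
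\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:poincare}
\|v\|_2^2\leq C\|\nabla v\|_2^2,\qquad v\in H^1_0(\Omega).
\end{equation}
For small $\omega$ the form of $P$ is coercive on $H_0^1$ of every disc of radius at most $3D$. Let $z\in Z\cap B_{R'+2D}$ and $r\leq3D$. If $u$ had a strict sign on $\partial B_r(z)$, the maximum principle and Harnack's inequality would give $u(z)\neq0$. Hence each of these circles meets $Z$. For $v\in C_c^\infty(\Omega)$, the one-dimensional Poincar\'e inequality on the circles gives
\[
\int_{B_{3D}(z)}v^2\leq C\int_{B_{3D}(z)}|\nabla v|^2.
\]
The same holds for $z=x_j$, because $v=0$ on $B_1(x_j)$. Every point of $B_{R'}$ is within distance less than $2D$ of a center of one of these two kinds. A maximal $D$-separated set of such centers gives a cover with bounded overlap, and \eqref{eq:poincare} follows.

For $g\in L^\infty(\Omega)$ let $v=\mathcal Tg\in H^1_0(\Omega)$ solve $-\dv A\nabla v=g$. We claim that $\|\mathcal Tg\|_\infty\leq C\|g\|_\infty$. Let $|g|\leq1$, $x'\in\Omega$, and $\xi(x)=\e^{-\vartheta|x-x'|}$. Testing the equation with $\xi^2v$ gives
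\[
\int A\nabla(\xi v)\cdot\nabla(\xi v)=\int g\xi^2v+\int v^2A\nabla\xi\cdot\nabla\xi\leq\|\xi\|_2\|\xi v\|_2+K\vartheta^2\|\xi v\|_2^2.
\]
For small $\vartheta=\vartheta(K)$, \eqref{eq:poincare} yields $\|\xi v\|_2\leq C$. Then \eqref{eq:moser} gives $|v(x')|\leq C$, as claimed.

For small $\omega$, the equation $v=-\mathcal T(W(1+v))$ can now be solved by a Neumann series, with $|v|\leq1/2$. Extend $v$ by zero and put $p=1+v$, so that $Pp=0$ in $\Omega$. For $\zeta\in C_c^\infty(G)$, the function $u\zeta\in H^1$ is continuous and vanishes outside $\Omega$. Hence it belongs to $H^1_0(\Omega)$. Since $A$ is symmetric,
\begin{align*}
\int p^2A\nabla f\cdot\nabla\zeta&=\int A\nabla u\cdot\nabla(p\zeta)-\int A\nabla p\cdot\nabla(u\zeta)\\
&=-\int Wup\zeta+\int Wpu\zeta=0.\qedhere
\end{align*}
\end{proof}

The next reduction is classical, cf.~\cite[Chapter~16]{AIM}.

\begin{lemma}\label{lem:qc}
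There is a $K'$-quasiconformal homeomorphism $\Phi$ of the plane with $\Phi(0)=0$ and $\max_{\overline{B_R}}|\Phi|=1/3$ such that $h=f\circ\Phi^{-1}$ is harmonic in $\Phi(G)$.
\end{lemma}

\begin{proof}
The eigenvalues of $A'=p^2A$ lie in $[1/K',K']$. At points of $G$ with $\nabla f\neq0$ put $e=\nabla f/|\nabla f|$, and let $\tilde A$ be the symmetric matrix with $\det\tilde A=1$ and $\tilde Ae=A'e$. Elsewhere let $\tilde A$ be the identity. Since $(K'-A')(A'-1/K')\geq0$, we have
\[
0<\tr\tilde A=\frac{1+|A'e|^2}{A'e\cdot e}\leq K'+\frac1{K'} .
\]
Thus $1/K'\leq\tilde A\leq K'$, and $\dv\tilde A\nabla f=0$ in $G$. By the measurable Riemann mapping theorem there is a $K'$-quasiconformal $\Phi$ whose Jacobian matrix satisfies $\Phi'\tilde A(\Phi')^{T}=(\det\Phi')\,\mathrm{Id}$ almost everywhere. This change of variables turns the form of $\tilde A$ into the Dirichlet integral, so $h$ is harmonic. The normalization is achieved by a translation and a dilation.
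\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
\emph{Step 1: the holes.} For $j\geq0$ put
\[
y_j=\Phi(x_j),\qquad\ell_j=\max_{|x-x_j|\leq1}|\Phi(x)-y_j|.
\]
By the choice of $D$ and $\Lambda$ we have $B_{10\ell_j}(y_j)\subset\Phi(B_D(x_j))$ and $B_{12}\subset\Phi(B_{R'})$. So the discs $B_{10\ell_j}(y_j)$ are pairwise disjoint, $\ell_j\leq|y_j|/10$ for $j\geq1$, and $h$ is harmonic in $B_{12}\setminus\bigcup_j\overline{B_{\ell_j}(y_j)}$.

For each $j$ some point of $\Phi(\overline{B_R})$ has distance at least $1/6$ from $y_j$. Hence \eqref{eq:qs} gives $\ell_j\geq cR^{-K'}\geq R^{-b}$ for large $R$, where $b=K'+1$.

Let $\mathcal J=\{j\geq1\colon|y_j|\leq5\}$. For $J\subset\mathcal J$, \eqref{eq:astala} applied to $\Phi^{-1}$ and $B_{10}$ gives
\[
\pi\,\#J\leq\Bigl|\Phi^{-1}\Bigl(\bigcup_{j\in J}B_{\ell_j}(y_j)\Bigr)\Bigr|\leq CR^2\Bigl(\sum_{j\in J}\ell_j^2\Bigr)^{1/K'}.
\]
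Thus Proposition~\ref{prop:weight} applies to the holes indexed by $\mathcal J$, with $a=1/K'$. Let $\psi$ be the resulting weight, with $\sigma=R^{\beta_0}$ and $\beta_0=2-\gamma/(16K)$.

For $j\geq1$ the solution $u$ has no zero in $B_{2D}(x_j)$. Put $m_j=|u(x_j)|$. By Harnack's inequality and $1/2\leq p\leq3/2$,
\begin{equation}\label{eq:harnack}
cm_j\leq|h|\leq Cm_j\quad\text{on }B_{10\ell_j}(y_j),\qquad j\in\mathcal J.
\end{equation}

\emph{Step 2: the Carleman estimate.} As in \cite{DF,LMNN}, we use the identity
\[
\int|\bar\partial F|^2\e^{2\psi}=\int|\partial F+2F\partial\psi|^2\e^{2\psi}+\frac12\int|F|^2\Delta\psi\,\e^{2\psi}
\]
for smooth weights and $F\in C_c^\infty$. Let $w\in C_c^\infty(\R^2\setminus\{0\})$ be real. Our weight satisfies $\Delta\psi\geq\sigma/250\geq1$ away from the origin. We mollify $\psi$, apply the identity to $F=\partial w$ and to $F=w$, and use $|\partial w|=|\bar\partial w|$. In the limit we obtain
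\begin{equation}\label{eq:carleman}
4\int w^2\e^{2\psi}\leq\int|\Delta w|^2\e^{2\psi}.
\end{equation}

Let $\eta$ be the product of the following standard cutoff functions. For each $j\geq0$ one factor vanishes on $B_{2\ell_j}(y_j)$ and equals one outside $B_{3\ell_j}(y_j)$. One further factor equals one on $B_{10}$ and is supported in $B_{11}$. Put $w=\eta h$. The function $h$ is harmonic in the disc of radius $R^{-b}$ around every point of the support of $\eta$. Gradient estimates for harmonic functions therefore give
\[
|\Delta w|\leq CR^{2b}\cdot
\begin{cases}
m_j&\text{on }B_{3\ell_j}(y_j),\ j\in\mathcal J,\\
\sup_{B_D}|u|&\text{on }B_{3\ell_0}\setminus B_{2\ell_0},\\
\sup_{B_{\Lambda R}}|u|&\text{on }B_{11}\setminus B_3 .
\end{cases}
\]
Outside these sets $\Delta w=0$, because $B_{3\ell_j}(y_j)$ does not meet $B_3$ if $|y_j|>5$.

Let $j\in\mathcal J$. The maximum of $\psi$ on $\overline{B_{6\ell_j}(y_j)}$ is attained at a boundary point $z_j$. On $B_{\ell_j}(z_j)$ we have $\eta=1$. Since $\e^{2\psi}$ is subharmonic there, \eqref{eq:harnack} gives
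\[
\int_{B_{\ell_j}(z_j)}w^2\e^{2\psi}\geq c\,m_j^2\ell_j^2\e^{2\psi(z_j)}.
\]
On the other hand, $\Gamma_\psi(y_j,\ell_j)\geq(2b+1)\log R$ implies
\[
\int_{B_{3\ell_j}(y_j)}|\Delta w|^2\e^{2\psi}\leq CR^{-2}m_j^2\ell_j^2\e^{2\psi(z_j)}.
\]
The discs $B_{\ell_j}(z_j)$ are disjoint. So for large $R$ the contributions of all $j\in\mathcal J$ are absorbed by the left-hand side of \eqref{eq:carleman}.

From $|U|\leq\sigma/10$ and $R^{-b}\leq\ell_0\leq1/30$ we get
\begin{align*}
\psi&\geq-\sigma/10&&\text{on }B_1,\\
\psi&\leq\sigma(b\log R+1)&&\text{on }B_{3\ell_0}\setminus B_{2\ell_0},\\
\psi&\leq-4\sigma/5&&\text{on }B_{11}\setminus B_3.
\end{align*}
We conclude that
\begin{equation}\label{eq:wbound}
\|w\|_{L^2(B_1)}\leq CR^{2b}\Bigl(\e^{\sigma(b\log R+2)}\sup_{B_D}|u|+\e^{-\sigma/2}\sup_{B_{\Lambda R}}|u|\Bigr).
\end{equation}

\emph{Step 3: pointwise bounds and scaling.} Let $x\in B_R\setminus B_D$ and $y=\Phi(x)$. Then $|y|\leq1/3$ and $y\notin B_{10\ell_0}$. We claim that
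\[
|u(x)|\leq CR^b\|w\|_{L^2(B_1)}.
\]
If $y\in B_{4\ell_j}(y_j)$ for some $j\geq1$, then $|y_j|\leq5/9$ and $B_{\ell_j}(z_j)\subset B_1$. The claim then follows from $|u(x)|\leq Cm_j$ and \eqref{eq:harnack}. Otherwise $w=h$ is harmonic in $B_{R^{-b}}(y)$, and it follows from the mean value property. Together with \eqref{eq:wbound} we obtain, for large $R$,
\begin{equation}\label{eq:small}
\sup_{B_R}|u|\leq\exp\bigl(CR^{\beta_0}\log R\bigr)\sup_{B_D}|u|+\e^{-R}\sup_{B_{\Lambda R}}|u|.
\end{equation}

Finally, let $M$ be arbitrary. Choose $s\in(0,1/D]$ with $s^2M\leq\omega$, and apply \eqref{eq:small} to $u(s\,\cdot)$ with radius $R/s$. Since $\beta_0<\beta$, the theorem follows for $R\geq R_0(K,M)$.
\end{proof}

\section{Eigenvalue lifting and approximation of solutions}\label{sec:approx}

In this section constants depend on $K$ and $M$. The first lemma allows us to replace an approximate solution by an exact one. The Dirichlet problem in $B_R$ cannot be used for this, since zero may be an eigenvalue. Instead we move all eigenvalues away from zero by a potential supported outside $B_R$.

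\begin{lemma}\label{lem:solve}
For sufficiently large $R$ there is a linear map $f\mapsto w$ from $L^2(B_R)$ to $H^1(B_R)$, preserving real functions, such that
\[
Pw=f\ \text{ in }B_R,\qquad\|w\|_\infty\leq\e^{CR^\beta}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Restrict $A$ and $W$ to $[-2R,2R)^2$ and regard them as coefficients on the torus $\mathbb T=\R^2/(4R\Z)^2$. Let $x^*=(3R/2,0)$, and consider
\[
P_t=P+t\one_{B_2(x^*)},\qquad t\in[0,1],
\]
in $L^2(\mathbb T)$, with eigenvalues $\lambda_1(t)\leq\lambda_2(t)\leq\dots$.

Let $u$ be a real normalized eigenfunction of $P_t$ with eigenvalue in $[-1,1]$. Its periodic extension solves an equation on $\R^2$ whose potential is bounded by $M+2$. The disc $B_{3R}(x^*)$ contains a fundamental domain. Theorem~\ref{thm:three} and \eqref{eq:moser} thus give
\[
\frac1{4R}\leq\sup|u|\leq2\e^{(3R)^\beta}\sup_{B_1(x^*)}|u|\leq C\e^{(3R)^\beta}\|u\|_{L^2(B_2(x^*))}.
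\]
Hence $\|u\|^2_{L^2(B_2(x^*))}\geq\theta:=\e^{-CR^\beta}$.

The functions $\lambda_k$ are non-decreasing, Lipschitz continuous and piecewise analytic \cite[Chapter~VII]{Kato}. By first order perturbation theory, $\lambda_k'(t)\geq\theta$ for almost every $t$ with $|\lambda_k(t)|\leq1$. For $\tau\in(0,1]$ the set $\{t\colon|\lambda_k(t)|<\tau\}$ therefore has measure at most $2\tau/\theta$. It is empty unless $\lambda_k(0)\leq1$. By comparison with $-K^{-1}\Delta-M$, this leaves at most $C'R^2$ indices $k$.

Choose $\tau=\theta/(4C'R^2)$. Then there is $t\in[0,1]$ with $\|P_t^{-1}\|\leq1/\tau$. We extend $f$ by zero and put $w=P_t^{-1}f$. Since $B_2(x^*)$ does not meet $B_R$, we have $Pw=f$ in $B_R$. The bound on $\|w\|_\infty$ follows from \eqref{eq:moser}.
\end{proof}

The second lemma replaces the expansion into harmonic polynomials used in \cite{BK}. Its proof is the trace and determinant argument from the theory of harmonic functions of polynomial growth, see \cite{Li,CM}. Let $\mathcal S$ be the closed subspace of $L^2(B_3;\R)$ consisting of the solutions of $Pu=0$ in $B_3$.

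\begin{lemma}\label{lem:width}
For each $m\geq1$ there is a closed subspace of $\mathcal S$ of codimension at most $m$ on which
\[
\sup_{B_1}|u|\leq C\e^{-cm}\|u\|_{L^2(B_3)} .
\]
\end{lemma}

\begin{proof}
By Caccioppoli's inequality the restriction map $\mathcal S\to L^2(B_2)$ is compact. Let $1\geq s_1\geq s_2\geq\dots$ be its singular values. In view of \eqref{eq:moser} it suffices to show $s_m\leq C\e^{-cm}$ for large $m$. Assume $s_m>0$, and let $X$ be the span of the first $m$ singular vectors. The forms $q_r(u)=\int_{B_r}u^2$, $r\in[2,3]$, are positive definite on $X$.

Let $2\leq r<r'\leq3$, and let $u_1,\dots,u_m$ be a $q_{r'}$-orthonormal basis of $X$. By \eqref{eq:moser},
\[
\sum_iu_i(x)^2=\sup\{u(x)^2\colon u\in X,\ q_{r'}(u)=1\}\leq\frac{C}{(r'-|x|)^{2}} .
\]
Integration over $B_r$ shows that the trace of $q_r$ with respect to $q_{r'}$ is at most $C_2/(r'-r)$. By the inequality of arithmetic and geometric means, the corresponding determinant satisfies
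\[
\det(q_r/q_{r'})\leq\Bigl(\frac{C_2}{m(r'-r)}\Bigr)^m .
\]
Divide $[2,3]$ into $k=\lfloor m/(\e C_2)\rfloor$ equal intervals and multiply these inequalities. We obtain $s_m^{2m}\leq\det(q_2/q_3)\leq\e^{-km}$, that is, $s_m\leq\e^{-k/2}$.
\end{proof}

\section{Bounds on the density of states}\label{sec:dos}

We can now state and prove the local form of our result. Recall that $\beta=2-\gamma/(32K)$, and let $\Lambda$ be as in Theorem~\ref{thm:three}.

\begin{theorem}\label{thm:local}
Let $K\geq1$ and $E_0>0$. There are $C_3,R_1\geq1$, depending only on $K$ and $E_0$, such that the following holds. Let $A$ and $\rho$ satisfy \eqref{eq:ell}, let $|V|\leq E_0$, and let $G\subset\R^2$ be open. Let $R\geq R_1$, and let $I\subset[-E_0,E_0]$ be an interval with $|I|\leq\exp(-C_3R^\beta)$. Then
\begin{equation}\label{eq:local}
\tr\bigl(\one_{B_R(x)}\,\chi_I(H_G)\,\one_{B_R(x)}\bigr)\leq C_3R^\beta\qquad\text{whenever }B_{\Lambda R}(x)\subset G .
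\end{equation}
If $G$ is bounded, then with $C=C(K,E_0)$
\begin{equation}\label{eq:finite}
\tr\chi_I(H_G)\leq CR^{\beta-2}|G|+C\,|\{x\in G\colon\dist(x,\partial G)<\Lambda R\}| .
\end{equation}
\end{theorem}

\begin{proof}
Fix $E\in I$ and put $W=\rho(V-E)$, so that $|W|\leq M:=2KE_0$. Let $\mathcal K$ be the real Hilbert space of real functions in the range of $\chi_I(H_G)$. Since $H_G$ commutes with complex conjugation, an orthonormal basis of $\mathcal K$ is also an orthonormal basis of this range. Every $\varphi\in\mathcal K$ satisfies
\[
P\varphi=f:=\rho(H_G-E)\varphi,\qquad\|f\|_2\leq C|I|\,\|\varphi\| .
\]
By \eqref{eq:moser} we have $\|\varphi\|_\infty\leq C\|\varphi\|$. Thus every orthonormal system $(\varphi_i)$ in $\mathcal K$ satisfies
\begin{equation}\label{eq:trivial}
\sum_i\varphi_i(x)^2\leq C,\qquad x\in G .
\end{equation}

To prove \eqref{eq:local} we may take $x=0$. Let $w$ be the solution of $Pw=f$ in $B_{\Lambda R}$ given by Lemma~\ref{lem:solve}. If $C_3$ is large enough, then $\|w\|_\infty\leq\e^{-R}\|\varphi\|$. The function $u=\varphi-w$ depends linearly on $\varphi$, solves $Pu=0$ in $B_{\Lambda R}$, and is bounded there by $C\|\varphi\|$.

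We apply Lemma~\ref{lem:width} with $m=\lceil2R^\beta/c\rceil$. It yields a closed subspace $\mathcal K_0\subset\mathcal K$ of codimension at most $m$ on which $\sup_{B_1}|u|\leq C\e^{-2R^\beta}\|\varphi\|$. Theorem~\ref{thm:three} now gives
\[
\sup_{B_R}|\varphi|\leq\sup_{B_R}|u|+\|w\|_\infty\leq C\e^{-R}\|\varphi\|,\qquad\varphi\in\mathcal K_0 .
\]
Hence an orthonormal basis $(\varphi_i)$ of $\mathcal K_0$ satisfies $\sum_i\varphi_i^2\leq C\e^{-2R}$ on $B_R$. Each of the at most $m$ remaining basis vectors of $\mathcal K$ contributes at most one to the trace. The trace is therefore at most $m+CR^2\e^{-2R}$, which proves \eqref{eq:local} after enlarging $C_3$.

For \eqref{eq:finite}, choose a maximal $R$-separated subset of $\{x\in G\colon\dist(x,\partial G)\geq\Lambda R\}$. It has at most $C|G|/R^2$ points. We use \eqref{eq:local} on the discs of radius $R$ around these points, and \eqref{eq:trivial} on the rest of $G$.
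\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $R=(C_3^{-1}\log(1/\varepsilon))^{1/\beta}$. If $R<R_1$, then $\log(1/\varepsilon)$ is bounded and the claim follows from \eqref{eq:trivial}. Otherwise $R\leq\log(1/\varepsilon)$, so $Q$ is covered by at most $C|Q|/R^2$ discs of radius $R$. By \eqref{eq:local} with $G=\R^2$,
\[
\frac1{|Q|}\tr\bigl(\one_Q\,\chi_I(H)\,\one_Q\bigr)\leq CR^{\beta-2}\leq C\bigl(\log(1/\varepsilon)\bigr)^{-(2-\beta)/\beta}.
\]
Since $(2-\beta)/\beta\geq\gamma/(64K)$, the theorem holds with $c_*=\gamma/64$.
\end{proof}

\end{document}
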